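# Quantum confinement at tangency points and the Boscain–Laurent conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boscain and Laurent asked whether the Laplace–Beltrami operator of an almost-Riemannian manifold is essentially self-adjoint on the complement of the singular set. The question has remained open in the presence of tangency points, even for generic surfaces. We prove that the answer is positive for every complete almost-Riemannian surface, and for generic structures on compact manifolds of every dimension. We also prove essential self-adjointness for sub-Laplacians whose measure has a non-integrable power singularity along a hypersurface, with no condition on tangency points. Finally, we show that the unrestricted conjecture is false in every dimension $n\ge3$.

## 1. Introduction

A *sub-Riemannian structure* on a connected $n$-manifold $M$ is a smooth bundle map $E\to TM$, where $E$ is a Euclidean bundle and the images $X_1,\dots,X_m$ of local orthonormal frames are bracket generating. Write $D_p=\operatorname{span}\{X_i(p)\}$ and $\nabla u=(X_1u,\dots,X_mu)$. The structure is *complete* if its Carnot–Carathéodory distance is complete.

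Let $Z\subset M$ be closed, and let $\mu$ be a smooth positive measure on $\Omega=M\setminus Z$. We study
$$H=\sum_i X_i^*X_i\quad\text{on }L^2(\Omega,\mu),\qquad \operatorname{Dom}H=C_c^\infty(\Omega),$$
where $X_i^*$ is the formal adjoint with respect to $\mu$. If $Z$ is a hypersurface, a point $p\in Z$ with $D_p\subset T_pZ$ is called a *tangency* (or *characteristic*) point.

The structure is *almost-Riemannian* if $E$ has rank $n$ and $E\to TM$ is invertible on a dense set. In this case we always take, in local coordinates,
$$f=\det(X_1,\dots,X_n),\qquad Z=\{f=0\},\qquad \mu=|f|^{-1}dx .$$
Then $\mu$ is the Riemannian volume of $\Omega$ and $-H$ is its Laplace–Beltrami operator. Generic almost-Riemannian surfaces and their tangency points were studied in [ABS, ABCGS].

If $H$ is essentially self-adjoint, its closure is a direct sum over the components of $\Omega$. Quantum particles, heat and waves then cannot cross $Z$, although geodesics can. This is called *quantum confinement*.

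### Previous results

Boscain and Laurent asked whether $H$ is essentially self-adjoint on almost-Riemannian surfaces [BL, Question Q]. They proved it for compact orientable surfaces of step two, which have no tangency points. They conjectured the same in every dimension, and for non-equiregular sub-Riemannian structures with Popp's measure; see the formulations in [PRS, FPR].

The best general results known to me are the following.

* Prandi, Rizzi and Seri [PRS] proved the almost-Riemannian conjecture when $Z$ is a compact hypersurface **without tangency points** and $f$ is locally $\pm$ a power of a defining function. They left the other cases open, including explicit examples on surfaces.
* Franceschi, Prandi and Rizzi [FPR] proved the sub-Riemannian analogue, again **without tangency points**.
* Beschastnyi [B] allowed tangency points on generic surfaces. He determined the domain of the closure of the perturbed operator $H+h/s^2$, where $s$ defines $Z$ and $h>0$ on $Z$.

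For $H$ itself, the problem at tangency points is recorded as open in [BBP] and [GM]. The latter singles out the model $X_1=\partial_x$, $X_2=(y-x^2)\partial_y$.

### New results

**Theorem 1.** *On every complete almost-Riemannian surface, $H$ is essentially self-adjoint.*

There is no assumption on $Z$, on the step, or on the tangency points.

**Theorem 2.** *Let $M$ be a complete sub-Riemannian manifold. Suppose that each point of $Z$ has coordinates $(z,t)\in\mathbb R^{n-1}\times\mathbb R$ in which*
$$Z=\{t=0\},\qquad \mu=|t|^{-\gamma}h(z,t)\,dz\,dt,\qquad \gamma\ge1,\quad h>0\text{ smooth}. \tag{1}$$
*Then $H$ is essentially self-adjoint.*

Here $Z$ may be non-compact and its set of tangency points is arbitrary. For the regular structures of [PRS] and the Popp-regular structures of [FPR], this removes the hypothesis that there are no tangency points. For example, it covers Popp's Laplacian for complete rank-two structures in dimension three whenever $0$ is a regular value of $\det(X_1,X_2,[X_1,X_2])$.

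In dimension $n\ge4$, the singular set of a generic almost-Riemannian structure need not be a manifold. Confinement still holds.

**Theorem 3.** *Let $M$ be compact and let $E$ be a Euclidean bundle of rank $n=\dim M$. For a $C^\infty$-open and dense set of almost-Riemannian structures $E\to TM$, the operator $H$ is essentially self-adjoint.*

Explicit sufficient conditions are given in Section 5. Beyond dimension two, some condition is necessary.

**Theorem 4.** *For every $n\ge3$ there is an almost-Riemannian structure on $\mathbb T^n$ for which $H$ is not essentially self-adjoint. For $n\ge7$ it can be chosen so that $Z$ is a smooth embedded hypersurface without tangency points.*

I do not know whether a counterexample with $Z$ a smooth hypersurface exists for $3\le n\le6$.

The method of [PRS, FPR] rests on a sharp Hardy inequality for the distance to $Z$, and this distance is not smooth near tangency points. Our main idea is to add to the operator a large multiple of a first-order elliptic operator, $\partial_t+(1-\Delta_z)^{1/2}$. This repairs the Hardy inequality. An estimate that is uniform in the coupling constant then allows us to remove the added term.

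All functions are real. Norms and scalar products without subscripts are those of $L^2(\mu)$.

## 2. Reduction to a local problem

Since $H\ge0$, it is essentially self-adjoint if and only if every $w\in L^2(\mu)$ satisfying
$$(H+1)w=0\quad\text{in the sense of distributions on }\Omega$$
vanishes [RS, Theorem X.26]. **Fix such a $w$ throughout Sections 2–5.** It is smooth on $\Omega$ by Hörmander's theorem.

Let $W$ be the closure of $C_c^\infty(\Omega)$ for the norm $(\|u\|^2+\|\nabla u\|^2)^{1/2}$. A *multiplier* is a bounded continuous function $\zeta$ on $\Omega$ whose distributional gradient $\nabla\zeta$ is bounded. Its support is the closure of $\{\zeta\ne0\}$ in $M$. By Friedrichs mollification, $\zeta W\subset W$.

Call $p\in M$ *good* if $\chi w\in W$ for some $\chi\in C_c^\infty(M)$ with $\chi(p)\neq0$. The remaining points form a closed set $S\subset Z$.

Let $\zeta$ be a multiplier with compact support disjoint from $S$. A partition of unity shows that $\zeta w\in W$ and that $\nabla w$ is square integrable near $\operatorname{supp}\zeta$. By density,
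$$\langle\nabla w,\nabla(\zeta v)\rangle+\langle w,\zeta v\rangle=0\qquad(v\in W). \tag{2}$$
Taking $v=\zeta w$ gives the usual Agmon identity
$$\|\nabla(\zeta w)\|^2+\|\zeta w\|^2=\|w\nabla\zeta\|^2 . \tag{3}$$

**Lemma 5.** *If $M$ is complete and $S=\emptyset$, then $w=0$.*

*Proof.* Closed balls are compact, and $|\nabla d(p_0,\cdot)|\le1$ in distributions [GN]. Use $\zeta=\min\{1,(2-d(p_0,\cdot)/k)_+\}$ in (3) and let $k\to\infty$. ∎

The next lemma is a local version of the Hardy–Agmon argument used in [NN, PRS]. It only requires the weight to vanish on $S$, rather than on all of $Z$.

**Lemma 6.** *Let $U\subset M$ be open and let $\Omega'$ be a union of components of $U\cap\Omega$. Let $\phi>0$ be continuous on $\Omega'$, with $\nabla\phi$ bounded, and suppose that $\phi$ tends to zero at every point of $S\cap U\cap\overline{\Omega'}$. Suppose that, for some $\theta<1$,*
$$\|u\,\nabla\phi/\phi\|^2\le\theta\|\nabla u\|^2+C\|u\|^2\qquad(u\in C_c^\infty(\Omega')). \tag{4}$$
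*Then $\chi1_{\Omega'}w\in W$ for every $\chi\in C_c^\infty(U)$.*

*Proof.* Apply (3) to $\zeta=\chi1_{\Omega'}\min\{1,(\phi-\tau)_+/\varepsilon\}$. For fixed $\varepsilon$, these multipliers have uniformly bounded gradients. Letting $\tau\downarrow0$ and using weak compactness, we obtain
$$u_\varepsilon:=\chi1_{\Omega'}\min\{1,\phi/\varepsilon\}\,w\in W,\qquad \|\nabla u_\varepsilon\|\le\|u_\varepsilon\nabla\phi/\phi\|+\|w\nabla\chi\| .$$
By density and Fatou's lemma, (4) holds for $u_\varepsilon$. Hence $(1-\sqrt\theta)\|\nabla u_\varepsilon\|\le C\|w\|$. Now let $\varepsilon\downarrow0$. ∎

We also use a standard source of Hardy inequalities. If $F=\sum F_iX_i$ with smooth coefficients, expanding $\sum\|X_iu+F_iu\|^2\ge0$ gives, for test functions $u$,
$$\|\nabla u\|^2\ge\int\big(\operatorname{div}_\mu F-|F|^2\big)u^2\,d\mu,\qquad |F|^2=\sum F_i^2 . \tag{5}$$

## 3. Hypersurfaces with arbitrary tangency

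We first work on $\mathbb T^{n-1}_z\times(0,\infty)_t$ with $\mu=t^{-\gamma}dz\,dt$ and $\gamma\ge1$. Let $\mathcal C$ be the space of smooth compactly supported functions on this open half-cylinder.

Let $Y_i$ be finitely many vector fields and $b_i$ functions, all smooth and compactly supported on $\mathbb T^{n-1}\times\mathbb R$. No bracket condition is imposed. Put
$$L_i=Y_i+b_i,\qquad P=\sum_iY_i^*L_i .$$
Let $V$ be the closure of $\mathcal C$ for the norm $\|u\|_V^2=\|u\|^2+\sum\|Y_iu\|^2$. Fix $\lambda>0$ so large that
$$\langle(P+\lambda)u,u\rangle\ge\tfrac12\|u\|_V^2\qquad(u\in\mathcal C). \tag{6}$$

**Proposition 7.** *The space $(P+\lambda)\mathcal C$ is dense in $L^2(\mu)$.*

*Proof.* Define
$$\Lambda=(1-\Delta_z)^{1/2},\qquad B=\partial_t+\Lambda,\qquad P_K=P+\lambda+KB\quad(K>0).$$
These operators preserve $\mathcal C$.

**Step 1: an estimate uniform in $K$.** For $u\in\mathcal C$, integration by parts in $t$ gives
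$$\langle Bu,u\rangle=\tfrac\gamma2\|t^{-1/2}u\|^2+\|\Lambda^{1/2}u\|^2\ge0, \tag{7}$$
$$\|Bu\|^2=\|\partial_tu\|^2+\|\Lambda u\|^2+\gamma\|t^{-1/2}\Lambda^{1/2}u\|^2 .$$
Thus $\|Bu\|$ controls $u$ and all its first derivatives.

If $c$ is smooth and compactly supported, then $[\Lambda,c]$ has order zero on each torus, uniformly in $t$. So $[B,c]$ is bounded on $L^2(\mu)$. Since $B$ commutes with the coordinate derivatives, $\|[L_i,B]u\|\le C\|Bu\|$. Applying (7) to $L_iu$, we find
$$\langle Pu,Bu\rangle=\sum_i\langle L_iu,BL_iu\rangle+\sum_i\langle L_iu,[L_i,B]u-b_iBu\rangle\ge-C\|u\|_V\|Bu\| .$$
Consequently $\langle P_Ku,Bu\rangle\ge K\|Bu\|^2-C\|u\|_V\|Bu\|$. By (6) and (7), also $\|u\|_V\le2\|P_Ku\|$. Together these give
$$\|u\|_V+K\|Bu\|\le C_0\|P_Ku\|\qquad(u\in\mathcal C), \tag{8}$$
with $C_0$ independent of $K$.

**Step 2: $P_K\mathcal C$ is dense for large $K$.** Put $a_i=Y_it$. For $F=-t^{-1}\sum a_iY_i$ we have
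$$\operatorname{div}_\mu F-|F|^2=\gamma|a|^2t^{-2}+O(t^{-1}).$$
Also $\langle b_iu,Y_iu\rangle=-\frac12\int\operatorname{div}_\mu(b_iY_i)u^2d\mu\ge-C\int t^{-1}u^2d\mu$. Use (5) for the fields $Y_i$, together with (7) and $\gamma\ge1$. This gives
$$\langle P_Ku,u\rangle\ge\int\Big(\frac{|a|^2}{t^2}+\frac{K/2-C_1}{t}+\lambda\Big)u^2\,d\mu\qquad(u\in\mathcal C), \tag{9}$$
with $C_1$ independent of $K$. Take $K$ so large that $K/2-C_1\ge\sup|a\cdot b|$.

Let $v\in L^2(\mu)$ be orthogonal to $P_K\mathcal C$. Then $P_K^*v=0$ in distributions, where
$$P_K^*=\sum L_i^*Y_i+\lambda+K(-\partial_t+\gamma/t+\Lambda).$$
For $\zeta=\zeta(t)\in C_c^\infty(0,\infty)$, the function $u=\zeta v$ satisfies
$$P_K^*u=\sum_i\big(L_i^*(a_i\zeta'v)-a_i\zeta'\,Y_iv\big)-K\zeta'v. \tag{10}$$
The right side has the form $\alpha_0+\sum Y_i^*\alpha_i$ with compactly supported $\alpha_i\in L^2$. It therefore belongs to the dual space $V'$.

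We justify pairing (10) with $u$. Let $J_k$ be standard convolution mollifiers; they commute with $\partial_t$ and $\Lambda$. For smooth first-order differential operators $L,L'$, both $[L,J_k]$ and $[[L,J_k],L']$ tend strongly to zero on compactly supported $L^2$ functions. This is Friedrichs' lemma: the commutators are locally bounded families of pseudodifferential operators of order zero, and they tend to zero on smooth functions. We have
$$[L_i^*Y_i,J_k]=L_i^*[Y_i,J_k]+Y_i[L_i^*,J_k]+[[L_i^*,J_k],Y_i]$$
and $J_kY_i^*=Y_i^*J_k-[Y_i^*,J_k]$. Hence $P_K^*J_ku\to P_K^*u$ in $V'$. By (6) and (7), $J_ku$ is Cauchy in $V$. Thus $J_ku\to u$ in $V$, and since $\zeta$ is arbitrary, $Y_iv\in L^2_{\rm loc}$.

Apply (9) to $J_ku$ and pass to the limit. When (10) is paired with $\zeta v$, the terms containing $Y_iv$ cancel. We obtain
$$\int\Big(\frac{|a|^2}{t^2}+\frac{K/2-C_1}{t}+\lambda\Big)\zeta^2v^2d\mu\le\int\Big(|a|^2\zeta'^2+(a\cdot b-K)\zeta\zeta'\Big)v^2d\mu .$$
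This inequality extends to $\zeta=\min\{1,t/\varepsilon\}$ by dominated convergence, using approximations for which $\zeta$, $\zeta'$ and $\zeta/t$ stay bounded. For this function $0\le\zeta'\le\zeta/t$. Our choice of $K$ then gives $\lambda\|\zeta v\|^2\le0$, so $v=0$.

**Step 3: $P_K\mathcal C$ is dense for every $K>0$.** Suppose it is dense for some $K$. By (8), the map $P_Ku\mapsto KBu$ extends to an operator $R$ on $L^2(\mu)$ with $\|R\|\le C_0$. On $\mathcal C$,
$$P_{K'}=\big(I+(K'/K-1)R\big)P_K .$$
The first factor is invertible if $|K'/K-1|<1/C_0$, and then $P_{K'}\mathcal C$ is dense. Any positive value is reached in finitely many such steps.

**Step 4: the limit $K\to0$.** We argue as in the proof of Wüst's theorem [RS, Theorem X.14]. Let $v$ be orthogonal to $(P+\lambda)\mathcal C$. For $0<K<1$ choose $u_K\in\mathcal C$ with $\|P_Ku_K-v\|\le K$. By (8), both $u_K$ and $KBu_K$ are bounded in $L^2(\mu)$. For $\psi\in\mathcal C$,
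$$\langle KBu_K,\psi\rangle=K\langle u_K,B^*\psi\rangle\longrightarrow0 .$$
So $KBu_K\to0$ weakly, and $\|v\|^2=\lim\langle v,P_Ku_K\rangle=\lim\langle v,KBu_K\rangle=0$. ∎

We return to $M$ and $w$.

**Proposition 8.** *Every point of $Z$ near which (1) holds is good.*

*Proof.* Identify a small chart with a subset of $\mathbb T^{n-1}\times\mathbb R$, and let $\chi$ be a smooth cutoff supported in it. Consider the side $t>0$, and extend $w$ by zero outside a small neighborhood of $\operatorname{supp}\chi$. In Proposition 7 take
$$Y_i=\chi\sqrt h\,X_i,\qquad b_i=2\sqrt h\,X_i\chi .$$
Then $Pu=hH(\chi^2u)$. With adjoints taken for $t^{-\gamma}dz\,dt$, it follows that
$$(P^*+\lambda)w=(\lambda-h\chi^2)w\in L^2 .$$
By (6) and the Lax–Milgram theorem, there is $\tilde w\in V$ for which $(P^*+\lambda)\tilde w$ equals the same right side. Proposition 7 gives $w=\tilde w$. Since multiplication by $\chi$ maps $V$ continuously into $W$, we get $\chi1_{\{t>0\}}w\in W$. The side $t<0$ is identical. ∎

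Proposition 8 and Lemma 5 prove **Theorem 2**.

## 4. Arbitrary surfaces: proof of Theorem 1

Near every point of an almost-Riemannian surface there are coordinates and an orthonormal frame of the form
$$X_1=\partial_x,\qquad X_2=f(x,y)\partial_y$$
(see [ABS] and [BL, §1]). By Proposition 8, $S\subset\{f=0,\ df=0\}$ in such a chart. By Lemma 5, it remains to prove that the origin is good when $f(0)=0$ and $df(0)=0$.

Work on $U=(-\ell,\ell)^2$ with $\ell$ small. Constants $C$ are independent of $\ell$, while constants $C_\ell$ may depend on it. Put
$$r=(|f|+|df|^2)^{1/2},$$
using the Euclidean norm. Since $|d(r^2)|\le C|df|\le Cr$ almost everywhere, $r$ is Lipschitz. Thus $r\le C\ell$ on $U$. Define
$$\delta(x,y)=\min_{|x'|\le\ell}\Big\{\Big|\int_{x'}^x|f(s,y)|\,ds\Big|+\ell\,r(x',y)\Big\}. \tag{11}$$
This function is Lipschitz, is positive on $U\cap\Omega$, and vanishes on $S\cap U$. Almost everywhere,
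$$|\delta_x|\le|f|,\qquad|\delta_y|\le C\ell,\qquad\text{so}\quad|\nabla\delta|^2\le(1+C\ell^2)f^2. \tag{12}$$
We shall apply Lemma 6 with $\phi=\delta^{1/3}$.

**Claim A: $|f|\le C_\ell\,\delta^{2/3}$.**

Fix $(x,y)$ and a minimizer $x'$ in (11). Let $J$ be the interval between $x$ and $x'$. Put $m=\max_J|f(\cdot,y)|$ and $r_0=r(x',y)$. Then $\sqrt m\le r_0+C|J|$.

If $|J|\le r_0$, then $m\le Cr_0^2\le C_\ell\delta^2$, which suffices.

Otherwise $m\le C|J|^2$. On any interval $J'$ of length $h$, comparison with the affine Taylor polynomial gives
$$\max_{J'}|f|\le C\Big(h^{-1}\int_{J'}|f|+h^2\Big).$$
Assuming $m>0$, choose $J'\subset J$ containing a maximum point, with $h=c\sqrt m$ and $c$ a small constant. Absorbing the last term gives $m^{3/2}\le C\int_J|f|\le C\delta$. This proves Claim A.

**Claim B: for $u\in C_c^\infty(U\cap\Omega)$ and each fixed $y$,**
$$\int\frac{|f|u^2}{\delta^2}\,dx\le(4+C\ell)\int\frac{u_x^2}{|f|}\,dx+C_\ell\int\frac{u^2}{|f|}\,dx. \tag{13}$$

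Suppress $y$, and let $T=\{x\in[-\ell,\ell]:\delta(x)=\ell r(x)\}$. On $T$ we have $f^2/\delta^2\le r^2/\ell^2\le C$ wherever $f\ne0$. So the contribution of $T$ is covered by the last term of (13).

By the triangle inequality, every minimizer in (11) lies in the closed set $T$. For $x\notin T$, the same inequality shows that a minimizer can be taken to be an endpoint of the component of $[-\ell,\ell]\setminus T$ containing $x$. Each component therefore splits into at most two intervals $J$, each having an endpoint $c\in T$ such that
$$\delta(x)=\ell r_0+\Big|\int_c^x|f|\Big|\quad(x\in J),\qquad r_0=r(c).$$
It suffices to prove (13) on each such $J$, with uniform constants. By symmetry, assume that $c$ is the left endpoint.

If $|J|\le r_0$, then $|f|\le Cr_0^2$ on $J$, and again $f^2/\delta^2\le C$.

Suppose $|J|>r_0$. Expand $\int_J|f|^{-1}\big(u_x-|f|u/(2\delta)\big)^2\ge0$ and integrate by parts, using $\delta_x=|f|$. This gives
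$$\int_J\frac{|f|u^2}{\delta^2}\le4\int_J\frac{u_x^2}{|f|}+\frac{2u(c)^2}{\ell r_0}.$$
If $r_0=0$, then $u$ vanishes near $c$ and the last term is absent. Otherwise, let $J_0=(c,c+r_0)\subset J$. There $|f|\le Cr_0^2$, so
$$u(c)^2\le\frac2{r_0}\int_{J_0}u^2+2r_0\int_{J_0}u_x^2\le Cr_0\int_J\frac{u^2}{|f|}+Cr_0^3\int_J\frac{u_x^2}{|f|}.$$
Since $r_0^2/\ell\le C\ell$, this proves Claim B.

By (12) and Claim A, $\nabla\phi$ is bounded. Integrating (13) in $y$ and using (12) gives (4) with
$$\theta=\tfrac19(1+C\ell^2)(4+C\ell).$$
This is less than $1$ for small $\ell$. By Lemma 6 the origin is good, and Theorem 1 follows. ∎

## 5. Generic structures: proof of Theorem 3

### 5.1. The generic conditions

Let $\Sigma_k\subset M$ be the set where $E\to TM$ has corank $k$. Near $p\in\Sigma_k$, take the Schur complement of an invertible $(n-k)\times(n-k)$ block of the matrix $(X_1,\dots,X_n)$. After rescaling one row, we obtain a smooth $k\times k$ matrix $A$ with
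$$A(p)=0,\qquad f=\det A,$$
whose corank is that of the structure. We impose two conditions.

* **(G1)** The map $E\to TM$ is transverse to the rank strata. Equivalently, each such $A$ is a submersion at $p$.
* **(G2)** At each $p\in\Sigma_2$, the restriction to $D_p$ of the Hessian of $f$ takes both signs, or else $n=4$ and this restriction is definite.

These conditions hold on an open dense set. For (G1), this is Thom transversality to the Whitney stratification by rank. Under (G1), $\Sigma_k$ has codimension $k^2$, so (G2) is vacuous for $n\le3$.

For $n=4$, the 1-jets of corank two for which the restricted Hessian is degenerate have codimension $5>n$.

For $n\ge5$, the 1-jets of corank two for which $dA:D_p\to\mathbb R^{2\times2}$ has rank at most two have codimension $4+2(n-4)>n$. If this rank is at least three, (G2) holds. Indeed, $\det$ has signature $(2,2)$, so it takes both signs on every three-dimensional subspace.

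The closures of these exceptional sets of jets are fibrewise semialgebraic and have the same codimensions. Avoiding them is an open dense condition.

We now assume (G1), (G2) and compactness of $M$, and prove $w=0$. By Proposition 8, $S\subset\bigcup_{k\ge2}\Sigma_k$.

### 5.2. Points of corank two

**Lemma 9.** *A point $p\in\Sigma_2$ is good if the Hessian of $f$ takes both signs on $D_p$.*

*Proof.* We apply Lemma 6 on $\Omega'=U\cap\{f>0\}$ for a small neighborhood $U$ of $p$. The other side is handled by replacing $f$ with $-f$. Below, $o(1)$ refers to the limit at $p$.

Rotate the frame by a constant orthogonal matrix so that $X_iX_jf(p)=2c_i\delta_{ij}$. Each of the sets $I_\pm=\{i:\pm c_i>0\}$ has one or two elements. For $i\in I_+\cup I_-$ put $x_i=X_if/(2c_i)$. Then $X_jx_i=\delta_{ij}+o(1)$.

The vectors $v_i=X_iA(p)$ are mutually orthogonal for the quadratic form $\det$, and $\det v_i=c_i$. Let $Q$ be the orthogonal complement of those with $c_i\ne0$. Diagonalizing $\det$ on $Q$ gives
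$$f=\sum_{i\in I_+\cup I_-}c_ix_i^2+y^2-\tilde y^2+o(|A|^2). \tag{14}$$
Here $y,\tilde y$ are linear forms in $A$ that vanish on $v_i$ for $i\in I_+\cup I_-$. We set $y=0$ if $|I_+|=2$, and $\tilde y=0$ if $|I_-|=2$. The sum of all the squares $x_i^2,y^2,\tilde y^2$ is comparable to $|A|^2$.

The remaining vectors $v_j$ span a totally isotropic subspace of $Q$. They vanish unless $Q$ has signature $(1,1)$. In that case they lie on one null line, which a hyperbolic rotation of $(y,\tilde y)$ contracts as much as we wish. Thus $|\nabla y(p)|$ can be made arbitrarily small without changing the $c_i$.

Write $|x|^2=\sum_{I_+}x_i^2$. For a constant $N\ge1$ to be chosen, set
$$s=\sum_{I_+}c_ix_i^2+y^2,\qquad\phi^2=|x|^2+Ny^2 .$$
Then $s\le C_2\phi^2$ with $C_2=\max\{1,\max_i c_i\}$, and $s$ is comparable to $\phi^2$ for fixed $N$. On $\Omega'$, (14) gives $f\le(1+o(1))s$ and $|A|^2=O(s)$. So $\phi$ is positive on $\Omega'$. It has bounded gradient and vanishes on $\Sigma_2\cap U$.

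Fix $j\in I_-$, and put $\kappa=|c_j|$ and $F^-=\kappa s^{-1}x_jX_j$. We have $\operatorname{div}_\mu X_i=-X_if/f+O(1)$ and $X_js=o(\sqrt s)$. Since $f\le2s$,
$$\operatorname{div}_\mu F^--|F^-|^2=\frac{\kappa+o(1)}s+\frac{2\kappa^2x_j^2}{sf}-\frac{\kappa^2x_j^2}{s^2}\ge\frac{\kappa+o(1)}s .$$

Next put $F^+=-\phi^{-2}\sum_{I_+}x_iX_i$. Then
$$\operatorname{div}_\mu F^+-|F^+|^2=\frac{|x|^2}{\phi^4}+\frac1{\phi^2}\Big(\frac{2(s-y^2)}f-|I_+|+o(1)\Big)\ge\frac{|x|^2}{\phi^4}-\frac{2/N+o(1)}{s}.$$
Here we used $f\le(1+o(1))s$, $|I_+|\le2$ and $y^2\le\phi^2/N$.

Finally, $\nabla y(p)$ is orthogonal to the orthonormal vectors $\nabla x_i(p)$. Therefore
$$\frac{|\nabla\phi|^2}{\phi^2}\le\frac{|x|^2}{\phi^4}+\frac{C_2N|\nabla y(p)|^2+o(1)}s .$$

Choose $N$ with $2/N\le\kappa/4$. Then choose $y$ with $C_2N|\nabla y(p)|^2\le\kappa/4$, and then shrink $U$. The fields $F^+$ and $F^-$ involve disjoint indices, so (5) applied to their sum gives
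$$\|\nabla u\|^2\ge\int\Big(\frac{|\nabla\phi|^2}{\phi^2}+\frac\kappa{4s}\Big)u^2\,d\mu\qquad(u\in C_c^\infty(\Omega')).$$
Since $|\nabla\phi|^2/\phi^2\le C/s$, this implies (4) with $\theta<1$. ∎

### 5.3. The remaining set is small

Write $|\cdot|$ for a fixed smooth volume on $M$. Near a point of $\Sigma_k$, let $s_1\le\dots\le s_k$ be the singular values of $A$.

Lebesgue measure on real $k\times k$ matrices induces on singular values a constant multiple of the density $\prod_{i<j}(s_j^2-s_i^2)$, which is at most $\prod_js_j^{2j-2}$. Integrate first over $s_1\le\eta/(s_2\cdots s_k)$. Since $A$ is a submersion, we obtain locally
$$|\{|f|\le\eta,\ s_j\le\rho\}|\le C\eta\,\rho^{\,j(j-1)}\qquad(2\le j\le k). \tag{15}$$

If $S=\emptyset$, Lemma 5 finishes the proof. Otherwise we claim that there is a continuous function $\varrho\ge0$ on $M$, positive on $\Omega$ and zero on $S$, with $\nabla\varrho$ bounded and
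$$|\{\varrho\le\rho,\ |f|\le\eta\}|\le C\eta\rho^4\qquad(\rho\text{ small},\ \eta>0). \tag{16}$$

If $n\ge5$, Lemma 9 gives $S\subset\bigcup_{k\ge3}\Sigma_k$. Let $\varrho$ be the distance to this union in an auxiliary Riemannian metric. Locally $s_3\le C\varrho$, so (15) gives (16).

If $n=4$, then $S$ is a finite set of points $p$ where the restricted Hessian is definite. Choose coordinates $(x,y)\in\mathbb R^2\times\mathbb R^2$ centred at $p$ with $D_p=\ker dy$. Put $\varrho=(|x|^4+|y|^2)^{1/4}$ near $p$, and extend it smoothly and positively elsewhere. Since $|\nabla y|\le C\varrho$, the gradient of $\varrho$ is bounded.

For small fixed $y$, one of the functions $\pm f(\cdot,y)$ is uniformly convex near $0$ and has a minimum there. In polar coordinates about this minimum, $|\partial_Rf|\ge cR$. So the set $\{x:|f(x,y)|\le\eta\}$ has area at most $C\eta$. Integration over $|y|\le\rho^2$ proves (16).

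The measure $\mu$ is infinite near $Z$, so we also need a decay estimate.

**Lemma 10.** *For $v\in W\cap L^\infty$ there are $C,\kappa>0$ such that $\int_{\{|f|\le\eta\}}v^2d\mu\le C\eta^\kappa$ for small $\eta$.*

*Proof.* By compactness and dyadic summation, it suffices to prove, near a point of $\Sigma_k$, that
$$\int_{\{|f|\le\eta\}}v^2dx\le C\eta^{1+\kappa}.$$
For a word $I$, write $X_I$ for the corresponding product of the $X_i$. Put $m_j=\max_{|I|=j}|X_If|$. By the bracket condition there is $d$ with $\max_{1\le j\le d}m_j\ge c|df|$ locally. Set $\kappa_j=2\cdot8^{-j}$ and $\epsilon=\kappa_d/k$. We divide $\{|f|\le\eta\}$ into three parts.

*(i) Points where $|X_if|\ge\eta^{1/4}$ for some $i$.* For small $\eta$, the flow of $X_i$ or $-X_i$ reaches $Z$ within time $\tau=2\eta^{3/4}$, staying in $\{|f|\le\eta\}$. Thus, at such a point $q$ and for $u\in C_c^\infty(\Omega)$,
$$u(q)^2\le\tau\int_{-\tau}^{\tau}\big(1_{\{|f|\le\eta\}}|X_iu|^2\big)(e^{sX_i}q)\,ds .$$
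The flows have bounded Jacobians. So the integral of $u^2dx$ over this part is at most $C\tau^2\eta\|\nabla u\|^2=C\eta^{5/2}\|\nabla u\|^2$. By density this holds for $v$.

*(ii) Points where $s_2\le\eta^\epsilon$, if $k\ge2$.* By (15), this part has volume at most $C\eta^{1+2\epsilon}$.

*(iii) The remaining points.* Here $|df|\ge c\,s_2\cdots s_k\ge c\eta^{\epsilon(k-1)}$. For small $\eta$, both $|df|$ and $\max_{j\le d}m_j$ are therefore at least $\eta^{\kappa_d}$, whereas $m_1<\eta^{\kappa_1}$. Hence there is $j<d$ with $m_j<\eta^{\kappa_j}$ and $m_{j+1}\ge\eta^{\kappa_{j+1}}$. For one of finitely many choices of $i$ and $g=X_If$ with $|I|=j$, we have
$$|g|\le\eta^{\kappa_j},\qquad|(X_ig)\,df-(X_if)\,dg|\ge\beta-C\eta^{1/4}\ge\beta/2,\qquad\beta:=\eta^{2\kappa_{j+1}}.$$
So some $2\times2$ minor of $d(f,g)$ has absolute value at least $c\beta$.

Fix one choice of $i$, $g$ and minor. Cover the corresponding points by $O(\beta^{-n})$ cubes of side $c'\beta$, each containing such a point. The second derivatives of $(f,g)$ are bounded. So, if $c'$ is small, $(f,g)$ is injective with Jacobian at least $c\beta/2$ in absolute value on every two-dimensional slice of each cube in the directions of the minor. By change of variables, the points in question have volume at most
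$$C\beta^{-n}\beta^{n-2}\beta^{-1}\eta^{1+\kappa_j}=C\eta^{1+2\kappa_{j+1}} .$$

Since $v$ is bounded, the three estimates prove the lemma. ∎

### 5.4. Conclusion

Let $g\in C_c^\infty(\Omega)$ and let $v=(H_F+1)^{-1}g$, where $H_F$ is the Friedrichs extension. Then $v\in W$. Also $v$ is bounded, because the resolvent of a Dirichlet form is sub-Markovian.

Apply Lemma 10 on $\{|f|\le\rho^{4/\kappa}\}$. Apply (16) on each of the $O(\log(1/\rho))$ remaining dyadic ranges of $|f|$. This gives
$$\int_{\{\varrho\le\rho\}}v^2d\mu\le C\rho^4\log(1/\rho). \tag{17}$$

Put $\zeta_j=\min\{1,(2^j\varrho-1)_+\}$ and $R_j=\{2^{-j-1}\le\varrho\le2^{-j+2}\}$. For large $j$, we have $\zeta_j=1$ on $\operatorname{supp}g$ and $g=0$ on $R_j$. Test the equation for $v$ against $\zeta_jw$ and subtract (2). We get
$$\langle g,w\rangle=\int(w\nabla v-v\nabla w)\cdot\nabla\zeta_j\,d\mu .$$
Identity (3), with a cutoff supported in $R_j$, bounds the $L^2$ norm of $\nabla w$ on $\operatorname{supp}\nabla\zeta_j$ by $C2^j\|1_{R_j}w\|$. The same estimate holds for $v$. By (17),
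$$|\langle g,w\rangle|^2\le C\,2^{4j}\|1_{R_j}v\|^2\|1_{R_j}w\|^2\le Cj\,\|1_{R_j}w\|^2 .$$
The sets $R_j$ have bounded overlap, so $\sum_j\|1_{R_j}w\|^2<\infty$. Since $\sum1/j=\infty$, we conclude that $\langle g,w\rangle=0$. As $g$ is arbitrary, $w=0$. This proves Theorem 3. ∎

## 6. Counterexamples: proof of Theorem 4

If $H$ is essentially self-adjoint, every $u\in L^2(\mu)$ with $Hu\in L^2(\mu)$ in distributions lies in $\operatorname{Dom}\overline H\subset W$. It therefore suffices to find such a $u$ with $\|\nabla u\|=\infty$. We do this for $n=3$ and $n=7$. Products with flat tori give the higher dimensions.

### Dimension three

On $\mathbb T^3$, with coordinates $(x_1,x_2,y)$, take the frame $\partial_{x_1},\partial_{x_2},f\partial_y$. Here $f$ is smooth and positive away from the origin, and $f=r^2+y^2$ near the origin, with $r=|x|$. The frame is bracket generating because $\partial_{x_1}^2f(0)\ne0$.

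Near the origin, on functions of $(r,y)$,
$$-H=\partial_r^2+\Big(\frac1r-\frac{2r}f\Big)\partial_r+f^2\partial_y^2+2yf\partial_y .$$
Put $\rho=(r^6+9y^2)^{1/6}$ and $G=\rho^{-1}$. Then $G_r=-r^5\rho^{-7}$ and $G_y=-3y\rho^{-7}$. Differentiating again gives
$$G_{rr}-r^{-1}G_r+r^4G_{yy}=0 .$$
Hence
$$-HG=-\frac{2y^2r^4}{f\rho^7}+(2r^2y^2+y^4)G_{yy}+2yfG_y=O(\rho),$$
because $r\le\rho$, $|y|\le\rho^3$ and $|G_{yy}|\le C\rho^{-7}$. Moreover, near the origin,
$$\int G^2d\mu\le C\iint|y|^{-2/3}\frac{r\,dr\,dy}{r^2+y^2}\le C\int_{-1}^1|y|^{-2/3}\log\frac2{|y|}\,dy<\infty .$$
On $\{|y|\le r^3\}$, however, $G_r^2/f\ge cr^{-6}$. So the energy of $G$ is at least $c\int_0^{r_0}r^{-2}dr=\infty$. We take $u=\chi G$, where $\chi$ is a cutoff equal to $1$ near the origin.

### Dimension seven

Write $\xi=(t,x)\in\mathbb R\times\mathbb R^5$ and put
$$q_\varepsilon(\xi)=(|x|^2-t^2)^2+\varepsilon|\xi|^4,\qquad\varepsilon>0 .$$
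On $\mathbb T^6$ let $f=\tau(t)\,q(\xi)$. Here $\tau$ is smooth and periodic, has only simple zeros, and equals $t$ near $0$. The function $q$ is smooth, equals $q_\varepsilon$ near the origin, and is positive elsewhere.

On $\mathbb T^6\times\mathbb T_y$ take the frame $\partial_t,\partial_{x_1},\dots,\partial_{x_5},f\partial_y$. It is bracket generating, since $f$ vanishes to finite order in $t$. The singular set $Z=\{\tau(t)=0\}$ is a smooth hypersurface, everywhere transverse to $\partial_t$.

Use polar coordinates $\xi=r\omega$ near the origin on the side $t>0$. Since $tq_\varepsilon$ is homogeneous of degree five,
$$d\mu=dr\,d\nu(\omega)\,dy,\qquad d\nu=\frac{d\omega}{(tq_\varepsilon)(\omega)}\quad\text{on the open hemisphere }S^5_+ .$$
On functions independent of $y$ we have $H=-\partial_r^2+r^{-2}\mathcal A$, where $\mathcal A$ is the nonnegative weighted Laplacian of $(S^5_+,\nu)$. We use the Friedrichs realization of $\mathcal A$.

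Fix a test function on $S^5_+$ equal to $1$ near the compact hypersurface $\{|x|=t\}$. As $\varepsilon\to0$, its energy stays bounded and its $L^2(\nu)$ norm tends to infinity. We may thus fix $\varepsilon$ with $\inf\operatorname{spec}\mathcal A<1/2$.

Choose $\Phi\ne0$ in the spectral subspace of $\mathcal A$ for $[0,1/2]$. Since $\nu$ has infinite mass, $\Phi$ is not constant, so $\mathcal A^{1/2}\Phi\neq0$. Define
$$\beta(a)=\tfrac12-\sqrt{\tfrac14+a},\qquad G(r)=r^{\beta(\mathcal A)}\Phi .$$
Because $\beta(\beta-1)=a$, we have $HG=0$ for small $r>0$. Because $-0.4<\beta\le0$ on $[0,1/2]$,
$$\int_0^1\|G(r)\|_{L^2(\nu)}^2dr<\infty,$$
whereas for every $r_0\in(0,1)$,
$$\int_0^{r_0}r^{-2}\|\mathcal A^{1/2}G(r)\|_{L^2(\nu)}^2dr\ge\|\mathcal A^{1/2}\Phi\|_{L^2(\nu)}^2\int_0^{r_0}r^{-2}dr=\infty .$$
Let $\chi(r)$ be a cutoff with small support, equal to $1$ near $0$. Put $u=\chi G$ on the side $t>0$, and $u=0$ elsewhere. Then $u$ and $Hu=-2\chi'G_r-\chi''G$ belong to $L^2(\mu)$, but $u$ has infinite energy. This proves Theorem 4. ∎
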